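# Non-minimal blow-up for the Yang–Mills equation at the lowest energy level

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed Riemannian four-manifold, the energy gap theorems assert that a Yang–Mills connection whose energy is close enough to the topological lower bound is an instanton. They require a positivity or genericity assumption on the metric. We show that the gap can fail without such an assumption. Every closed oriented four-manifold with $b_1=0$ and $b^+=1$, for instance $\mathbb{CP}^2$ or $\mathbb S^2\times\mathbb S^2$, carries a smooth metric for which the $SU(2)$-bundle of charge one admits non-minimal Yang–Mills connections with energies converging to $8\pi^2$. In particular, the set of Yang–Mills energies of a fixed bundle and a fixed smooth metric need not be discrete. The proof adapts a construction of Premoselli and Vétois for the Yamabe equation.

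## 1. Introduction

### 1.1. The problem and the main result

Let $(X,g)$ be a smooth, closed, connected, oriented Riemannian four-manifold, and let $P\to X$ be an $SU(2)$-bundle with $c_2(P)\ge0$. The energy of a connection $A$ on $P$ is
$$E_g(A):=\int_X|F_A|^2\,dv_g,$$
where $\mathfrak g:=\mathfrak{su}(2)$ carries the inner product $\langle a,b\rangle=-\operatorname{tr}(ab)$. Its critical points are the *Yang–Mills connections*. If $F_A^+$ denotes the self-dual part of the curvature, the Yang–Mills equation can be written as
$$d_AF_A^+=0,\tag{1.1}$$
and the Chern–Weil formula gives
$$E_g(A)=8\pi^2c_2(P)+2\|F_A^+\|_{L^2}^2.\tag{1.2}$$
The connections with $F_A^+=0$ are the *instantons*. We call the other solutions of (1.1) *non-minimal*, and we set
$$\gamma(P,g):=\inf\big\{\|F_A^+\|_{L^2}:\ A\text{ is a non-minimal solution of (1.1) on }P\big\}\in[0,\infty].$$

The *energy gap* is the statement that $\gamma(P,g)>0$. It is known under several assumptions on $g$, recalled in Subsection 1.2. This paper addresses the question of whether it holds for every metric.

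By the Łojasiewicz–Simon inequality [26], the energy is locally constant on the set of solutions of (1.1). The gap can therefore only fail through blow-up, and this blow-up must occur at the lowest energy level allowed by (1.2). Our main result shows that this happens.

**Theorem 1.1.** *Assume that $b_1(X)=0$, $b^+(X)=1$ and $c_2(P)=1$. Let $\hat g$ be any smooth metric on $X$ and let $O\subset X$ be a nonempty open set. There exist a smooth metric $g$, equal to $\hat g$ outside $O$, a point $x_0\in O$, and smooth irreducible Yang–Mills connections $(A_k)_{k\ge1}$ on $P$ for the metric $g$, such that*
$$E_g(A_k)>8\pi^2,\qquad E_g(A_k)\to8\pi^2,\qquad|F_{A_k}|^2dv_g\rightharpoonup8\pi^2\delta_{x_0}.\tag{1.3}$$
*In particular, $\gamma(P,g)=0$.*

The metric and the bundle in Theorem 1.1 do not depend on $k$. Thus $E_g$ has infinitely many critical values in every interval $(8\pi^2,8\pi^2+\varepsilon)$. Extending the structure group along a nontrivial homomorphism $SU(2)\to G$ shows that the gap also fails for every compact, connected, non-abelian group $G$.

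The theorem makes no assertion about real-analytic metrics, or about manifolds with other Betti numbers.

### 1.2. Earlier work and outline of the paper

Gap theorems go back to Bourguignon–Lawson [4], who obtained a pointwise version on the round sphere. Min-Oo [19] and Parker [20] proved the $L^2$ version under a positivity condition on the curvature which forces $b^+=0$. A conformally invariant refinement is in Gursky–Kelleher–Streets [15].

Feehan [9] proved the gap for *good* metrics, those for which $d_A^+$ is onto at all the instantons in the Uhlenbeck compactification. Under topological restrictions, these include generic metrics. The gap above the *flat* connections holds for every metric (Feehan [10]). The stronger property that all the Yang–Mills energies of a bundle form a discrete set is the subject of Feehan [11]. Theorem 1.1 shows that neither this property nor the gap above the instanton level holds for all smooth metrics. To our knowledge, it gives the first counterexample to either statement.

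Non-minimal solutions have been constructed with the help of symmetries by Sibner–Sibner–Uhlenbeck [25], Sadun–Segert [24], Parker [21] and Wang [29]. Variational aspects of bubbling are studied in Taubes [28] and Isobe–Marini [17], and obstructions to bubbling in Yin [31].

Our strategy comes from Premoselli–Vétois [23], who build on Brendle [5] and Brendle–Marques [6]. For a bubble of scale $\lambda$ attached to a solution of the Yamabe equation, they obtain a reduced energy of the form
$$-c\,\varepsilon^2\lambda^4+c'\lambda^{\frac{n-2}{2}},\qquad n\ge11.$$
The second term alone prevents blow-up. The first term is created by a perturbation of size $\varepsilon$ of the metric. It carries a lower power of $\lambda$, so it produces a critical point at a small scale however small $\varepsilon$ is. Perturbations placed in infinitely many disjoint balls then add up to one smooth metric with blow-up at the lowest level. Other recent non-compactness constructions for conformally invariant equations are in [13, 14, 30].

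For the Yang–Mills equation, the obstruction to correcting an instanton concentrated at $\xi$ is $\lambda^2\omega(\xi)$ to leading order, where $\omega$ is the self-dual harmonic form. This was found by Taubes [27]; see also Donaldson [7]. At a suitably degenerate zero of $\omega$, a perturbation of size $t$ reduces the energy to
$$8\pi^2+2\mu(\lambda)^2,\qquad\mu(\lambda)\approx c\,t\lambda^2+o(\lambda^2).$$
We balance the two terms of $\mu$ as in [23], with two differences. First, we must construct a harmonic form with infinitely many such zeros. Second, we do not compute the higher-order term. We only show that it cannot vanish for all admissible metrics, by a variant of the transversality argument of Freed–Uhlenbeck [12].

Fitting a metric to a closed two-form is a standard device in near-symplectic geometry. We refer to [3, 16] for this, and to [18, 22] for the creation and modification of zero circles.

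In Section 2 we construct the harmonic form and deduce Theorem 1.1 from a perturbation result, Theorem 2.2. Section 3 contains the Lyapunov–Schmidt reduction. In Section 4 we find critical points of the reduced energy and prove Theorem 2.2.

## 2. Birth points and a refined version of Theorem 1.1

The wedge product has signature $(3,3)$ on $\Lambda^2$. The map $[g]\mapsto\Lambda_g^+$ identifies conformal classes with positive subbundles of rank three, and $\Lambda_g^-$ is the wedge-orthogonal complement of $\Lambda^+_g$ (see [8, Section 1.1]). We write $P_g^+$ for the projection onto $\Lambda_g^+$.

**Definition 2.1.** A *harmonic pair* $(g,\omega)$ consists of a smooth metric $g$ and a closed, $g$-self-dual two-form $\omega$ with $\int_X\omega\wedge\omega=1$.

A point $p$ is a *birth point* of $(g,\omega)$ if there are coordinates $(z_1,z_2,y)\in\mathbb R\times\mathbb R\times\mathbb R^2$ centred at $p$, and a local frame $(\eta_1,\eta_2,\kappa)$ of $\Lambda_g^+$ with $d\kappa=0$, such that
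$$\omega=z_1\eta_1+z_2\eta_2+\theta(y)\kappa,\tag{2.1}$$
where $\theta(0)=0$ and $0$ is a non-degenerate minimum of $\theta$.

A birth point is an isolated zero of $\omega$. Near it, $\omega+t\kappa$ has no zero for small $t>0$ and a circle of zeros for small $t<0$.

**Theorem 2.2.** *Assume that $b_1(X)=0$, $b^+(X)=1$ and $c_2(P)=1$. Let $(g_0,\omega_0)$ be a harmonic pair with a sequence of distinct birth points converging to a point $x_0$, and let $O$ be a neighbourhood of $x_0$. Then there are smooth metrics $g$, equal to $g_0$ outside $O$ and arbitrarily close to $g_0$ in $C^\infty$, which admit smooth irreducible Yang–Mills connections on $P$ satisfying (1.3).*

In the rest of this section we construct pairs to which Theorem 2.2 applies.

**Lemma 2.3.** *Let $g$ be a metric and let $\omega$ be a two-form. Assume that $\omega$ is $g$-self-dual on an open set $N$ and that $\omega\wedge\omega>0$ on $X\setminus N$. Then there is a smooth metric $\mathcal R(g,\omega)$ for which $\omega$ is self-dual, and which equals $g$ wherever $\omega$ is $g$-self-dual. For fixed $N$, it depends smoothly on $(g,\omega)$.*

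*Proof.* Where $\omega\wedge\omega>0$, write $\omega=g(J\cdot,\cdot)$ and $|J|=(-J^2)^{1/2}$, and set
$$\mathcal R(g,\omega):=(\det|J|)^{-1/4}g(|J|\cdot,\cdot).$$
At such a point, $\omega=a\,e^1\wedge e^2+b\,e^3\wedge e^4$ in some oriented orthonormal coframe, with $a,b>0$. The new metric is $(ab)^{-1/2}\operatorname{diag}(a,a,b,b)$. It makes $\omega$ self-dual, and it equals $g$ if $a=b$. We may therefore extend it by $g$ on $N$. ∎

**Proposition 2.4.** *Assume that $b^+(X)\ge1$. Let $\hat g$ be a metric and let $O$ be a nonempty open set. There is a harmonic pair $(g_0,\omega_0)$, with $g_0=\hat g$ outside $O$, which has a sequence of distinct birth points converging to a point of $O$.*

*Proof.* Choose $\hat\omega$ so that $(\hat g,\hat\omega)$ is a harmonic pair. By unique continuation [1], $\hat\omega(x_0)\neq0$ for some $x_0\in O$. Darboux's theorem gives coordinates $x=(z,y)\in\mathbb C^2$, centred at $x_0$ and defined on a ball $\{|x|<3r_1\}\subset O$, in which $\hat\omega=\omega_z+\omega_y$. Here
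$$\omega_z=d\alpha_z,\qquad\alpha_z=\tfrac12\operatorname{Im}(\bar z\,dz),$$
and similarly for $y$.

*Step 1: one zero.* Let $b$ be smooth and nondecreasing, with $b(s)=s$ near $0$ and $b(s)=1$ for $s\ge r_1^2$. Let $\chi_1$ be a cutoff function supported in $\{|x|<2r_1\}$ and equal to $1$ on $\{|x|\le r_1\}$. Set
$$\omega':=d\big(b(|x|^2)(\alpha_z+\alpha_y)\big)+\frac\varepsilon2\,d\big(\chi_1\operatorname{Re}(z^2dy)\big).$$
This form extends by $\hat\omega$ to a closed form on $X$, cohomologous to $\hat\omega$. Its first term equals
$$b\,\hat\omega+\tfrac i2\,b'\,\partial|x|^2\wedge\bar\partial|x|^2,$$
which is a positive $(1,1)$-form for $x\ne0$. On $\{|x|\le r_1\}$ the second term is $\varepsilon\operatorname{Re}(z\,dz\wedge dy)$. This has nonnegative square and is wedge-orthogonal to all $(1,1)$-forms. For $|x|\ge r_1$ we have $\omega'=\hat\omega+O(\varepsilon)$.

We can thus fix $\varepsilon>0$ so that $\omega'\wedge\omega'>0$ on $\{0<|x|<3r_1\}$. Near the origin,
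$$\omega'=|y|^2\kappa\quad\text{at the points where }z=0,\qquad\kappa:=\omega_z+2\omega_y.$$

*Step 2: infinitely many zeros.* Choose a smooth function $\theta_1:\mathbb C\to[0,\infty)$ with the following properties:

- $\tau:=\theta_1-|y|^2$ has compact support and integral zero;
- the zeros of $\theta_1$ are $0$ and a sequence of non-degenerate minima converging to $0$.

For example, take $\theta_1=y_2^2+e^{-1/y_1^2}\sin^2(1/y_1)$ on a small disc whose boundary contains no zero, and extend it by a suitable positive function.

There is a compactly supported one-form $\beta_0$ on $\mathbb C$ with $d\beta_0=\tau\omega_y$. Let
$$\beta:=\chi_2(z)\big(\tau(y)\alpha_z+2\beta_0\big),$$
where $\chi_2$ is a cutoff function equal to $1$ near $0$. Then $\beta$ is supported in some ball $\{|x|<R\}$, and $d\beta=\tau\kappa$ at the points where $z=0$. For small $\delta>0$, let $\beta_\delta$ be the pull-back of $\beta$ by $x\mapsto x/\delta$, and set
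$$\omega_0:=\omega'+\delta^4d\beta_\delta,\qquad\theta(y):=\delta^2\theta_1(y/\delta).$$

In the ball $\{|x|<R\delta\}$, the form $\omega_0-\varepsilon\operatorname{Re}(z\,dz\wedge dy)$ equals $\theta\kappa$ where $z=0$, and its first derivatives are $O(\delta)$. Taylor's formula in $z=z_1+iz_2$ gives, in this ball,
$$\omega_0=z_1\eta_1+z_2\eta_2+\theta(y)\kappa,$$
with smooth forms
$$\eta_1=\varepsilon\operatorname{Re}(dz\wedge dy)+O(\delta),\qquad\eta_2=-\varepsilon\operatorname{Im}(dz\wedge dy)+O(\delta).$$
For small $\delta$, the forms $\eta_1,\eta_2,\kappa$ span a positive subbundle of rank three. Hence $\omega_0\wedge\omega_0>0$ in the whole chart, except on the compact subset $Z=\{z=0,\ \theta=0\}$ of this ball.

*Step 3: the metric.* Choose a metric $g'$ which equals $\hat g$ outside $\{|x|<R\delta\}$ and satisfies $\Lambda^+_{g'}=\operatorname{span}(\eta_1,\eta_2,\kappa)$ near $Z$. Let $g_0:=\mathcal R(g',\omega_0)$. Then $(g_0,\omega_0)$ is a harmonic pair, and every point of $Z\setminus\{x_0\}$ is a birth point. ∎

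*Proof of Theorem 1.1.* Apply Theorem 2.2 to the pair given by Proposition 2.4. ∎

## 3. Proof of Theorem 2.2 – Part 1: A Lyapunov–Schmidt reduction

From now on, $b_1(X)=0$, $b^+(X)=1$ and $c_2(P)=1$.

### 3.1. The geometric setting

Fix a harmonic pair $(g_*,\omega_*)$, a point $p$ and a small geodesic ball $U$ centred at $p$. Let $x=x_1+x_2\mathbf i+x_3\mathbf j+x_4\mathbf k\in\mathbb H$ be oriented normal coordinates on $U$, and let $r=|x|$. Let $\chi\in C_c^\infty(U)$ be a radial cutoff function equal to $1$ near $p$. Unless stated otherwise, adjoints and the Lebesgue norms $\|\cdot\|_q$ refer to $g_*$.

The construction has three parameters:

- a harmonic pair $(g,\omega)$ in a $C^6$-neighbourhood $\mathcal U$ of $(g_*,\omega_*)$;
- a centre $\xi\in\mathbb R^4$ with $|\xi|<r_0$;
- a scale $\lambda\in(0,\lambda_*)$.

We shall shrink $\mathcal U$, $r_0$ and $\lambda_*$ finitely many times. The constants $c,C>0$ do not depend on the three parameters, and we write $L:=|\ln\lambda|$.

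We keep the bubble at $p$ and move the metric. Let $S$ be the matrix $g(\xi)^{-1/2}$, let $\Gamma$ denote the Christoffel symbols of $g$ at $\xi$, and set
$$\Phi_\xi(x):=x+\chi(x)\Big(\xi+Sx-x-\tfrac12\Gamma(Sx,Sx)\Big),\qquad(\tilde g,\tilde\omega):=(\Phi_\xi^*g,\Phi_\xi^*\omega).$$
The map $\Phi_\xi$ is a diffeomorphism of $X$, close to the identity and equal to it outside $U$. It has the same two-jet at $0$ as $x\mapsto\exp^g_\xi(Sx)$. Therefore
$$\tilde g_{ij}=\delta_{ij}+O(r^2),\tag{3.1}$$
and this estimate can be differentiated twice in $\xi$.

We give the spaces of self-dual $L^2$ forms their natural inner product $\int_X\phi\wedge\phi'$. We define an isometry
$$T:L^2(\Lambda^+_{\tilde g})\to L^2(\Lambda^+_{g_*})\qquad\text{with}\qquad T\tilde\omega=\omega_*$$
in two steps. First apply, pointwise, the orthogonal factor in the polar decomposition of $P^+_{g_*}|_{\Lambda^+_{\tilde g}}$. Then apply the plane rotation of $L^2(\Lambda_{g_*}^+)$ which sends the image of $\tilde\omega$ to the nearby unit vector $\omega_*$.

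Let $\Pi:=TP^+_{\tilde g}$. This bounded operator on $L^2(\Lambda^2)$ depends smoothly on $\xi$ and on the pair, and its first two $\xi$-derivatives are uniformly bounded. By shrinking $\mathcal U$ and $r_0$, we can make it as close to $P^+_{g_*}$ as we wish.

We identify $\mathfrak g$ with $\operatorname{Im}\mathbb H$. We realize $P$ by gluing the trivial bundles over $U$ and $X\setminus\{p\}$ with the transition function $x/|x|$. Unless stated otherwise, all formulas are written in the trivialization over $X\setminus\{p\}$. In it, $\Pi$ acts componentwise on $\mathfrak g$-valued forms.

Let $W$ be the orthogonal complement of $\omega_*\otimes\mathfrak g$ in $L^2(\Lambda^+_{g_*})\otimes\mathfrak g$. Then
$$\Pi F=\Big(\int_XF\wedge\tilde\omega,\ \Pi^\perp F\Big)\in\mathfrak g\oplus W,\qquad\|\Pi F\|=\|P^+_{\tilde g}F\|_{L^2(\tilde g)}.\tag{3.2}$$

### 3.2. The ansatz

For $e\in\mathfrak g$, set
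$$\vartheta:=\frac{\operatorname{Im}(x\,d\bar x)}{r^2},\qquad v_\lambda:=\frac{\lambda^2}{\lambda^2+r^2},\qquad A:=\chi v_\lambda\vartheta,\qquad\zeta_e:=(1-\chi v_\lambda)e.$$
Where $\chi=1$, the trivialization over $U$ gives
$$A=\frac{\operatorname{Im}(\bar x\,dx)}{\lambda^2+r^2},\qquad F_A=\frac{\lambda^2\,d\bar x\wedge dx}{(\lambda^2+r^2)^2},\qquad\zeta_e=\frac{\bar xex}{\lambda^2+r^2}.$$
Thus $A$ and $\zeta_e$ are smooth on $X$, and near $p$ the connection $A$ is the standard Euclidean instanton of scale $\lambda$.

Where $\chi=1$, we also have $d_A^*d_A\zeta_e=0$ for the Euclidean metric. This amounts to the identity
$$\sum_i\partial_i^2(1-v_\lambda)=8r^{-2}v_\lambda^2(1-v_\lambda).$$
For $|e|=1$, the following bounds hold in $U$, and their left-hand sides vanish outside $U$:
$$|A|\le\frac{C\lambda^2}{r(\lambda+r)^2},\qquad|d_A\zeta_e|\le\frac{C\lambda^2}{(\lambda+r)^3},\qquad|F_A|+|\nabla_Ad_A\zeta_e|\le\frac{C\lambda^2}{(\lambda+r)^4}.\tag{3.3}$$

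On one-forms with values in $\operatorname{ad}P$ we use the norm
$$\|a\|_A:=\|\nabla_Aa\|_2+\|a\|_2.$$
The Kato and Sobolev inequalities give $\|a\|_4\le C\|a\|_A$.

If $a$ is smooth, then $B=A+a$ is $O(1/r)$ at $p$. Since $\tilde\omega$ is closed, Stokes' theorem gives
$$\int_XF_B\wedge\tilde\omega=\int_XB\wedge B\wedge\tilde\omega.\tag{3.4}$$
By density, (3.4) holds for all $a\in W^{1,2}$.

Write $dx\wedge d\bar x=-2(\mathbf i\sigma_1+\mathbf j\sigma_2+\mathbf k\sigma_3)$. The forms $\sigma_i$ are the standard self-dual forms, with $\sigma_1=dx_1\wedge dx_2+dx_3\wedge dx_4$. By (3.1) we can write $\tilde\omega(0)=\sum_if_i\sigma_i$, and we set
$$f(\xi):=2\pi^2(f_1\mathbf i+f_2\mathbf j+f_3\mathbf k).\tag{3.5}$$
Thus $f(\xi)$ is the image of $\omega(\xi)$ under a smooth trivialization of $\Lambda^+_g$.

**Lemma 3.1.** *For $|e|=1$ we have*
$$\|A\|_{4/3}+\|d_A\zeta_e\|_{4/3}+\|d_A^*d_A\zeta_e\|_2+\|\Pi d_Ad_A\zeta_e\|\le C\lambda^2L.\tag{3.6}$$
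*Moreover, in $C^2$ with respect to $\xi$,*
$$\Pi F_A=O(\lambda^2L),\qquad\int_XA\wedge A\wedge\tilde\omega=\lambda^2f(\xi)+O(\lambda^3).\tag{3.7}$$

*Proof.* By (3.1) and (3.3), the quantities $d_A^*d_A\zeta_e$ and $P^+_{\tilde g}F_A$ are pointwise $O(\lambda^2(\lambda+r)^{-2})$. So are the first two $\xi$-derivatives of $P^+_{\tilde g}F_A$. We also have $d_Ad_A\zeta_e=[F_A,\zeta_e]$ and $\Pi=\Pi P^+_{\tilde g}$. Integration then gives (3.6) and the first estimate in (3.7).

Since $\int r|A|^2=O(\lambda^3)$, the last integral in (3.7) equals
$$\lambda^2\int_{\mathbb R^4}v_1^2\,\vartheta\wedge\vartheta\wedge\tilde\omega(0)+O(\lambda^3),$$
and this expansion can be differentiated twice in $\xi$. We have $d\vartheta=-\vartheta\wedge\vartheta$ and
$$\int_{\{r=s\}}\vartheta\wedge\tilde\omega(0)=s^{-2}\int_{\{r<s\}}dx\wedge d\bar x\wedge\tilde\omega(0)=-s^2f(\xi).$$
Integrating by parts, we obtain
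$$\int_{\mathbb R^4}v_1^2\,\vartheta\wedge\vartheta\wedge\tilde\omega(0)=-f(\xi)\int_0^\infty(v_1^2)'(s)\,s^2\,ds=f(\xi).\qquad∎$$

We fix the centre and the scale of a connection by gauge-invariant conditions. Let $\rho_B:=\langle F_B\wedge F_B\rangle$. The derivative of $B\mapsto\rho_B$ vanishes in the directions $d_B\zeta$. In the direction $\iota_YF_B$, it equals the Lie derivative $\mathcal L_Y\rho_B$.

Let $I$ be the standard instanton of scale $1$ on $\mathbb R^4$. Let $Y_0=\sum_ix_i\partial_i$ and $Y_i=\partial_i$ for $1\le i\le4$. The form $\rho_I$ is a nonzero multiple of $(1+r^2)^{-4}dx_1\wedge\dots\wedge dx_4$, so the six forms $\rho_I,\mathcal L_{Y_0}\rho_I,\dots,\mathcal L_{Y_4}\rho_I$ are linearly independent. We can therefore choose $\psi_0,\dots,\psi_4\in C_c^\infty(\mathbb R^4)$ with
$$\int\psi_j\,\rho_I=0,\qquad\int\psi_j\,\mathcal L_{Y_i}\rho_I=\delta_{ij}.\tag{3.8}$$

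Define $K(B)\in\mathbb R^5$ and $Q(b)\in\mathfrak g$ by
$$K_j(B):=\int_U\psi_j(x/\lambda)\,\rho_B,\qquad\langle Q(b),e\rangle:=\lambda^{-2}\int_{\{r<\lambda\}}\langle b,d_A\zeta_e\rangle,$$
where the last integral uses the Euclidean metric. Both functionals are invariant under rescaling, and $K(A)=0$. We use the same letters for their analogues on $\mathbb R^4$, with $\lambda=1$ and $\chi=1$.

The next lemma is the usual non-degeneracy of the standard instanton (see [2]).

**Lemma 3.2.** *If $b\in L^4(\mathbb R^4)$ satisfies $d_I^*b=0$, $d_I^+b=0$, $DK(I)b=0$ and $Q(b)=0$, then $b=0$.*

*Proof.* On $\mathbb R^4$, the complexification of $d_I^*\oplus d_I^+$ consists of two copies of the Dirac operator on negative spinors, twisted by the complexified adjoint bundle. By conformal covariance, a harmonic spinor in $L^4(\mathbb R^4)$ becomes a harmonic spinor of class $L^{4/3}$ on the punctured sphere $\mathbb S^4$. A cutoff argument removes the puncture.

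On $\mathbb S^4$ the index is $4$, and the Lichnerowicz formula excludes positive harmonic spinors. Hence the $L^4$ kernel of $d_I^*\oplus d_I^+$ has real dimension at most $8$.

This kernel contains the forms $d_I\zeta_e$. It also contains the five forms $\iota_{Y_i}F_I$, because the $Y_i$ are conformal gradient fields. By (3.8), $DK(I)$ maps these five forms to a basis of $\mathbb R^5$, while it annihilates every $d_I\zeta_e$. Finally, the map $e\mapsto Q(d_I\zeta_e)$ is positive definite. So these forms span the kernel, and $(DK(I),Q)$ is injective on it. ∎

### 3.3. The reduction

Let $H:=\{b\in W^{1,2}:d_A^*b=0\}$, with the norm $\|\cdot\|_A$. Since $A$ is irreducible, $d_A^*:W^{1,2}\to L^2$ is onto.

**Lemma 3.3.** *The operator*
$$\mathcal T:H\to W\oplus\mathbb R^5,\qquad\mathcal Tb:=\big(\Pi^\perp d_Ab,\ DK(A)b\big),$$
*is an isomorphism, and $\|\mathcal T^{-1}\|\le CL$.*

*Proof.* *Step 1.* We claim that, for all $b\in W^{1,2}$,
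$$\|b\|_A\le C\big(\|d_A^*b\|_2+\|\Pi^\perp d_Ab\|+|DK(A)b|+|Q(b)|\big).\tag{3.9}$$
Since $\Pi$ is close to $P^+_{g_*}$, it suffices to treat $\Pi=P^+_{g_*}$. Suppose that, along a sequence $\lambda\to0$, there are forms $b$ with $\|b\|_A=1$ for which the sum on the right tends to $0$. By (3.4) and (3.6),
$$\Big|\int_Xd_Ab\wedge\omega_*\Big|\le C\|A\|_{4/3}\|b\|_4\to0.$$
Hence $\|d_A^+b\|_2\to0$. The Weitzenböck formula then gives
$$1\le C\|b\|_2^2+C\int_X|F_A||b|^2+o(1).\tag{3.10}$$

On $X\setminus\{p\}$, a subsequence converges weakly in $W^{1,2}_{\rm loc}$ to a form $b_\infty\in L^4$ with $d^*b_\infty=0$ and $d^+b_\infty=0$. A cutoff argument shows that these equations hold across $p$. Thus $b_\infty$ is harmonic, and it vanishes because $b_1(X)=0$. Together with the $L^4$ bound, this gives $\|b\|_2\to0$.

After rescaling by $\lambda$, a subsequence converges weakly in $W^{1,2}_{\rm loc}(\mathbb R^4)$ to a form satisfying the assumptions of Lemma 3.2. This limit is zero, so
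$$\int_{\{r<R\lambda\}}|F_A||b|^2\to0\qquad\text{for every }R.$$
The integral over the rest of $X$ is at most $CR^{-2}\|b\|_4^2$. This contradicts (3.10) and proves (3.9).

*Step 2.* Let $b\in H$. Choose $e$ so that $b':=b-d_A\zeta_e$ satisfies $Q(b')=0$. Since $DK(A)d_A\zeta_e=0$, estimates (3.6) and (3.9) give
$$\|b'\|_A\le C\|\mathcal Tb\|+C\lambda^2L|e|.$$
Since $d_A^*b=0$, we also have
$$c\lambda^2|e|^2\le\|d_A\zeta_e\|_2^2=-\int_X\langle b',d_A\zeta_e\rangle\le C\lambda^2L\,|e|\,\|b'\|_A.$$
Thus $|e|\le CL\|b'\|_A$, and so $\|b'\|_A\le C\|\mathcal Tb\|$ for small $\lambda$. As $\|d_A\zeta_e\|_A\le C|e|$, we obtain
$$\|b\|_A\le CL\|\mathcal Tb\|.$$

*Step 3.* The operator $d_A^*\oplus d_A^+$ has index
$$8c_2(P)-3(1-b_1+b^+)=2$$
(see [2, 8]). Since $d_A^*$ is onto and $W$ has codimension $3$, the operator $\mathcal T$ has index $2+3-5=0$ when $\Pi=P^+_{g_*}$. It is then invertible by Step 2.

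Steps 1 and 2 apply to all the operators on the segment from $P^+_{g_*}$ to $\Pi$. The continuity method completes the proof. ∎

**Proposition 3.4.** *For every $w\in W$ with $\|w\|<1$, there is a unique $a\in H$ with $\|a\|_A\le\lambda$ such that $B:=A+a$ satisfies*
$$\Pi^\perp F_B=\lambda^2w,\qquad K(B)=0.\tag{3.11}$$
*It satisfies $\|a\|_A\le C\lambda^2L^2$. The map*
$$\mathcal F(\lambda,\xi,w):=\Pi F_B$$
*is smooth. It depends continuously on the pair $(g,\omega)$, and smoothly along smooth families of pairs. Moreover,*
$$\lambda^{-2}\mathcal F(\lambda,\xi,w)=\big(f(\xi)+O(\lambda),\ w\big)\tag{3.12}$$
*in $C^2$ with respect to $(\xi,w)$.*

*Proof.* The map $\mathcal N(a):=(\Pi^\perp F_{A+a},K(A+a))$ is a polynomial on $H$. Its coefficients and their first two $\xi$-derivatives are uniformly bounded. Its linear part is $\mathcal T$, and by (3.7) its constant term is $O(\lambda^2L)$ in $C^2$ with respect to $\xi$.

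By Lemma 3.3, the contraction principle applies in the ball $\|a\|_A\le\lambda$. It gives existence, uniqueness and the stated bound. In this ball we also have $\|D\mathcal N(a)^{-1}\|\le CL$.

The dependence on the parameters follows from the implicit function theorem. We apply it in the fixed space $W^{1,2}$, to (3.11) together with the equation $d_A^*a=0$.

Differentiating $\mathcal N(a)=(\lambda^2w,0)$ shows that the first derivatives of $a$ in $(\xi,w)$ are $O(\lambda^2L^3)$, and that the second derivatives are $O(\lambda^2L^4)$. By (3.4), the first component of $\mathcal F$ is
$$\int_XA\wedge A\wedge\tilde\omega+\int_X(A\wedge a+a\wedge A+a\wedge a)\wedge\tilde\omega.$$
By (3.6) and Hölder's inequality, the second integral is $O(\lambda^4L^8)$ in $C^2$. Together with (3.7), this proves (3.12). ∎

The next proposition recovers solutions of (1.1) from the map $\mathcal F$. We shall need it both for $\mu\neq0$ and for $\mu=0$.

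**Proposition 3.5.** *Assume that $\mathcal F(\lambda,\xi,w)=\mu\nu$, where $\mu\in\mathbb R$ and $\nu$ is a unit vector orthogonal to the range of the full differential $D\mathcal F(\lambda,\xi,w)$. Let $\phi$ be the $\tilde g$-self-dual form with $\Pi\phi=\nu$. Then $B$ and $\phi$ are smooth, and*
$$P^+_{\tilde g}F_B=\mu\phi,\qquad d_B\phi=0.$$
*In particular, $B$ is a Yang–Mills connection for $\tilde g$, with energy $8\pi^2+2\mu^2$. Moreover, $F_B\in\Lambda^2\otimes\operatorname{ad}P$ has rank three on a nonempty open subset of $U$, so that $B$ is irreducible.*

*Proof.* The first equation follows from the definition of $\Pi$. For the second, we must show that the functional
$$\ell(b):=\langle\nu,\Pi d_Bb\rangle=\int_X\langle\phi\wedge d_Bb\rangle$$
vanishes on $W^{1,2}$.

*Step 1: the gauge directions.* The derivative $\partial_wB$ maps $W$ onto $H\cap\ker DK(B)$, so $\ell$ vanishes on this space. Hence there are $c_0,\dots,c_4\in\mathbb R$ and $\eta\in L^2$ such that
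$$\ell(b)=\sum_jc_jDK_j(B)b+\int_X\langle\eta,d_A^*b\rangle\qquad\text{for all }b\in W^{1,2}.\tag{3.13}$$
For a smooth section $\zeta$ of $\operatorname{ad}P$, we have $DK(B)d_B\zeta=0$ and
$$\ell(d_B\zeta)=\mu\int_X\langle\phi\wedge[\phi,\zeta]\rangle=0.$$
So $\eta$ is orthogonal to $d_A^*d_B\zeta$. Since $d_A^*a=0$,
$$d_A^*d_B\zeta=d_A^*d_A\zeta-g_*^{ij}[a_i,(\nabla_A)_j\zeta].$$
As $a\in L^4$, this defines a compact perturbation of $d_A^*d_A:W^{2,2}\to L^2$. It therefore has index zero, and we check that it is injective.

The connection $I$ has no parallel section of its adjoint bundle on the unit ball. By compactness and scaling,
$$\|\zeta\|_{L^4(\{r<\lambda\})}\le C\|d_A\zeta\|_2.$$
If $M$ is the mean of $|\zeta|$ on $X$, the Kato and Sobolev–Poincaré inequalities give
$$\big\||\zeta|-M\big\|_4\le C\|d_A\zeta\|_2.$$
Together these imply $\lambda M\le C\|d_A\zeta\|_2$, and so $\|\zeta\|_4\le C\lambda^{-1}\|d_A\zeta\|_2$. It follows that
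$$\int_X\langle d_A^*d_B\zeta,\zeta\rangle\ge\big(1-C\lambda^{-1}\|a\|_4\big)\|d_A\zeta\|_2^2\ge\tfrac12\|d_A\zeta\|_2^2.$$
The operator is thus bijective. Since smooth sections are dense in $W^{2,2}$, we conclude that $\eta=0$.

*Step 2: regularity.* Let $\psi:=\sum_jc_j\psi_j(\cdot/\lambda)$. By (3.13) and the Bianchi identity, $(\phi,a)$ solves
$$d_A\phi+[a\wedge\phi]=2\,d\psi\wedge F_B,$$
$$d_A^*a=0,\qquad P^+_{\tilde g}(d_Aa+a\wedge a)=\mu\phi-P^+_{\tilde g}F_A.$$

We use the following standard fact. Let $\mathcal D$ be a smooth first-order operator with injective symbol, let $V\in L^4$ and let $q\in\{2,3\}$. If $u$ and $\mathcal Du+Vu$ belong to $L^q$, then $u\in W^{1,q}$. To see this, write $V$ as the sum of a bounded term and a term $V'$ which is small in $L^4$. If $\mathcal P$ is a left parametrix of $\mathcal D$, then $(1+\mathcal PV')u\in W^{1,q}$, and $1+\mathcal PV'$ is invertible on both $L^q$ and $W^{1,q}$.

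This fact gives in turn $\phi\in W^{1,2}$, $a\in W^{1,3}$ and $\phi\in W^{1,3}$. The quadratic terms then belong to $L^6$, so $a$ and $\phi$ belong to $W^{1,6}$. Schauder theory now shows that they are smooth.

*Step 3: the multipliers vanish.* Since $\langle\nu,\partial_\lambda\mathcal F\rangle=0$, we have $\ell(\partial_\lambda B)=0$. Differentiating $K(B)=0$ in $\lambda$ and using (3.13), we obtain
$$\int_X(Y_0\psi)\rho_B=0.\tag{3.14}$$
Differentiating $K(B)=0$ in $\xi_i$ gives $\ell(\partial_{\xi_i}B)=0$. The assumption $\langle\nu,\partial_{\xi_i}\mathcal F\rangle=0$ therefore reads
$$\langle\nu,(\partial_{\xi_i}\Pi)F_B\rangle=0.$$

Let $\varphi_s:=\Phi_\xi^{-1}\circ\Phi_{\xi+se_i}$ and $V_i:=\partial_s\varphi_s|_{s=0}$. Lift $\varphi_s$ to $P$ by parallel transport, and let $B_s:=\varphi_s^*B$. Then $\partial_sB_s|_{s=0}=\iota_{V_i}F_B$.

The map $\varphi_s$ pulls $\Phi_\xi^*g$ back to $\Phi_{\xi+se_i}^*g$. By (3.2), the curve $s\mapsto\Pi|_{\xi+se_i}F_{B_s}$ thus has constant norm $|\mu|$. Its velocity at $s=0$ is orthogonal to $\nu$, because the curve passes through $\mu\nu$ if $\mu\ne0$ and vanishes identically if $\mu=0$. Hence $\ell(\iota_{V_i}F_B)=0$. By (3.13), this means that
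$$\int_X(V_i\psi)\rho_B=0,\qquad1\le i\le4.\tag{3.15}$$

On the support of $\psi$ we have $V_i=S^{-1}e_i+O(\lambda)$, and $S$ is close to the identity. Also $\|\rho_B-\rho_A\|_1\le C\|a\|_A$. Multiply (3.15) by $\lambda$ and rescale. By (3.8), equations (3.14) and (3.15) become a homogeneous linear system for $(c_0,\dots,c_4)$ whose matrix is close to $-\mathrm{Id}$. Thus all the $c_j$ vanish, and $\ell=0$.

Finally, on $\{r<\lambda\}$ the three singular values of $F_A$ are at least $c\lambda^{-2}$. If $F_B$ had rank less than three throughout this ball, we would have $\|F_B-F_A\|_2\ge c$. This is incompatible with $\|a\|_A\le\lambda$. ∎

## 4. Proof of Theorem 2.2 – Part 2: Critical points of the reduced energy

We now assume that $p$ is a birth point of $(g_*,\omega_*)$ and that it is the only zero of $\omega_*$ in $\overline U$.

Let $f_*$ be the function (3.5) associated with $(g_*,\omega_*)$. By (2.1), $f_*(0)=0$ and $Df_*(0)$ has rank two. If $\nu_0\in\mathfrak g$ is a unit normal to the range of $Df_*(0)$, then the Hessian of $\langle\nu_0,f_*\rangle$ is non-degenerate on $\ker Df_*(0)$.

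Write $q=(\xi,w)$, and set
$$G_\lambda(q):=\lambda^{-2}\mathcal F(\lambda,q)\quad\text{for }\lambda>0,\qquad G_0(q):=(f(\xi),w).$$
We first eliminate every variable except the scale.

**Lemma 4.1.** *For $(g,\omega)\in\mathcal U$ and $\lambda\in[0,\lambda_*)$, the system*
$$G_\lambda(q)=m\nu,\qquad DG_\lambda(q)^*\nu=0,\qquad\|\nu\|^2=1\tag{4.1}$$
*has a unique solution $(q,\nu,m)$ in a fixed small neighbourhood of $(0,\nu_0,0)$. The solution depends continuously on $(\lambda,g,\omega)$. It is smooth in $\lambda>0$ and along smooth families of pairs. If $s$ is any of these smooth parameters, then*
$$\partial_sm=\langle\nu,(\partial_sG_\lambda)(q)\rangle.\tag{4.2}$$

*Proof.* For $G=(f_*,w)$, the point $(0,\nu_0,0)$ solves (4.1). The linearized system is the identity on the $W$-components. On the remaining components it is the square system
$$Df_*(0)\dot\xi-\dot m\nu_0=0,\qquad D^2\langle\nu_0,f_*\rangle(0)\dot\xi+Df_*(0)^*\dot\nu=0,\qquad\langle\nu_0,\dot\nu\rangle=0.$$
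The first equation gives $\dot m=0$ and $\dot\xi\in\ker Df_*(0)$. Testing the second against $\ker Df_*(0)$ gives $\dot\xi=0$. Then $\dot\nu$ is parallel to $\nu_0$, and the third equation gives $\dot\nu=0$. The linearized system is therefore invertible.

By (3.12), after shrinking $\mathcal U$ and $\lambda_*$, all the maps $G_\lambda$ are as close to $(f_*,w)$ in $C^2$ as we wish. The inverse function theorem then gives existence, uniqueness and the dependence on the parameters. Formula (4.2) follows by differentiating the first equation in (4.1) and pairing with $\nu$. ∎

We write $m(\lambda)$ for the last component of this solution, and we define
$$\mu(\lambda):=\lambda^2m(\lambda).$$
Then $\mathcal F(\lambda,q)=\mu\nu$ and $|\mu(\lambda)|\le C\lambda^2$. The computation leading to (4.2) also gives $\mu'=\langle\nu,\partial_\lambda\mathcal F\rangle$. Hence **Proposition 3.5 applies at every critical point of $\mu$.**

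It remains to produce a critical point with $\mu\ne0$.

**Proposition 4.2.** *Let $\bar\lambda\in(0,\lambda_*)$, and let $\mathcal V\subset\mathcal U$ be a $C^\infty$-neighbourhood of $(g_*,\omega_*)$. There exist a harmonic pair in $\mathcal V$, equal to $(g_*,\omega_*)$ outside $U$, and numbers $0<\lambda_1<\lambda_0\le\bar\lambda$, such that*
$$|\mu(\lambda_1)|>|\mu(\lambda_0)|.\tag{4.3}$$

*Proof.* Suppose not. Then $|\mu|$ is nondecreasing on $(0,\bar\lambda]$ for every pair in $\mathcal V$ which equals $(g_*,\omega_*)$ outside $U$. By the continuity of $m$, every such pair satisfies
$$m(\lambda_0)=0\text{ for some }\lambda_0\in(0,\bar\lambda]\quad\Longrightarrow\quad m\equiv0\text{ on }[0,\lambda_0].\tag{4.4}$$

*Step 1: unfolding the birth point.* Let $\kappa$ be as in (2.1). Choose a one-form $\beta$, compactly supported in $U$, with $d\beta=\kappa$ near $p$. For small $t$, set
$$\omega_t:=\omega_*+t\,d\beta,\qquad g_t:=\mathcal R(g_*,\omega_t).$$
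Lemma 2.3 applies because $\omega_t$ is $g_*$-self-dual near $p$ and outside the support of $\beta$, while $\omega_*\ne0$ on $\overline U\setminus\{p\}$. Thus $(g_t,\omega_t)$ is a smooth family of harmonic pairs, equal to $(g_*,\omega_*)$ outside $U$. We write $m(\lambda;t)$ for the corresponding function.

We have $m(0;0)=0$. Since $\kappa(p)$ does not lie in the span of $\eta_1(p)$ and $\eta_2(p)$, formula (4.2) gives
$$\partial_tm(0;0)\neq0.\tag{4.5}$$
Fix a small $t_0>0$ such that the pairs belong to $\mathcal V$ for $|t|\le t_0$, and such that $m(0;\cdot)$ vanishes in $[-t_0,t_0]$ only at $0$. Then fix $\lambda_0\in(0,\bar\lambda]$ so small that $m(\lambda_0;t_0)$ and $m(\lambda_0;-t_0)$ have opposite signs.

The function $m(\lambda_0;\cdot)$ has a zero in $[-t_0,t_0]$. By (4.4), any such zero is also a zero of $m(0;\cdot)$. Hence
$$m(\lambda_0;\cdot)\text{ vanishes only at }t=0,\text{ and it changes sign there.}\tag{4.6}$$

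By (4.4) again, $\mu\equiv0$ on $(0,\lambda_0]$ for the pair $(g_*,\omega_*)$. Fix $\lambda_1\in(0,\lambda_0)$. It is a critical point of $\mu$ with value zero. Proposition 3.5 provides a centre $\xi$, a $\tilde g$-instanton $B$ and a $\tilde g$-self-dual form $\phi\not\equiv0$ with $d_B\phi=0$.

Let $U'\subset U$ be a nonempty open set on which $F_B$ has rank three, chosen so that $\Phi_\xi(U')$ contains neither $p$ nor $\xi$. In particular, $\tilde\omega\ne0$ on $U'$.

*Step 2: changing the metric while keeping the form.* Let $h$ be a smooth section of $\operatorname{Hom}(\Lambda^-_{\tilde g},\Lambda^+_{\tilde g})$, compactly supported in $U'$, with values orthogonal to $\tilde\omega$. For small $s$, let $\tilde g^s$ be the metric which has the volume form of $\tilde g$ and whose anti-self-dual bundle is the graph of $sh$.

This graph is wedge-orthogonal to $\tilde\omega$, so $\tilde\omega$ is $\tilde g^s$-self-dual. Setting $g^s:=(\Phi_\xi)_*\tilde g^s$, we obtain harmonic pairs $(g^s,\omega_*)$. The metric $g^s$ equals $g_*$ near $p$, near $\xi$ and outside $U$.

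For small $(s,t)$, let $m(\lambda;s,t)$ correspond to the pair $(\mathcal R(g^s,\omega_t),\omega_t)$. The function $f$ is unchanged near $0$ when $t=0$, so $m(0;s,0)=0$. By (4.5), for $(s,t)$ near the origin, $m(0;s,t)$ vanishes only if $t=0$.

By (4.6) and continuity, for every small $s$ there is a small $t$ with $m(\lambda_0;s,t)=0$. Property (4.4) gives $m(0;s,t)=0$, and hence $t=0$. Applying (4.4) once more, we obtain
$$m(\lambda_1;s,0)=0\qquad\text{for all small }s.\tag{4.7}$$

We differentiate (4.7) at $s=0$ by means of (4.2). The diffeomorphism $\Phi_\xi$ does not depend on $s$, since $g^s=g_*$ near $\xi$. The variation of $B$ contributes nothing, since $d_B\phi=0$. As $P^+_{\tilde g}F_B=0$ and $P^+_{\tilde g^s}(F_B+sh(F_B))=0$, we find
$$0=\big\langle\nu,(\partial_s\Pi)F_B\big\rangle=\big\langle\nu,\Pi(\partial_sP^+_{\tilde g^s})F_B\big\rangle=-\int_X\langle\phi\wedge h(F_B)\rangle.\tag{4.8}$$

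*Step 3: the contradiction.* On $U'$, the form $F_B$ is anti-self-dual of rank three. As $h$ varies, $h(F_B)$ therefore runs over all compactly supported sections of $\tilde\omega^\perp\otimes\operatorname{ad}P$, where $\tilde\omega^\perp\subset\Lambda^+_{\tilde g}$.

By (4.8), $\phi=\tilde\omega\otimes\sigma$ on $U'$ for some section $\sigma$ of $\operatorname{ad}P$. Then
$$0=d_B\phi=\tilde\omega\wedge d_B\sigma.$$
Since $\tilde\omega$ is non-degenerate on $U'$, it follows that $d_B\sigma=0$, and so $[F_B,\sigma]=0$. The values of $F_B$ span the Lie algebra, whose centre is trivial. Hence $\sigma=0$, and $\phi$ vanishes on $U'$.

The form $\phi$ is self-dual and $d_B$-closed. By the Weitzenböck formula, it satisfies $|\nabla_B^*\nabla_B\phi|\le C_B|\phi|$ on the connected manifold $X$. Aronszajn's unique continuation theorem [1] gives $\phi\equiv0$, which is a contradiction. ∎

*Proof of Theorem 2.2.* Let $p_k\to x_0$ be distinct birth points of $(g_0,\omega_0)$, which we may assume lie in $O$. They are isolated zeros of $\omega_0$. We can therefore choose small geodesic balls $U_k\subset O$ centred at $p_k$, with disjoint closures and radii tending to $0$, such that $p_k$ is the only zero of $\omega_0$ in $\overline{U_k}$.

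We construct harmonic pairs $(g_k,\omega_k)$ by induction, with $(g_k,\omega_k)=(g_{k-1},\omega_{k-1})$ outside $U_k$. The first $k-1$ steps leave the pair unchanged on $U_k$. The preceding results thus apply with
$$(g_*,\omega_*)=(g_{k-1},\omega_{k-1}),\qquad p=p_k,\qquad U=U_k.$$
Proposition 4.2 gives a pair $(g_k,\omega_k)$ satisfying (4.3), as close as we wish to $(g_{k-1},\omega_{k-1})$, with $\bar\lambda$ as small as we wish. By Lemma 4.1, inequality (4.3) persists in an open neighbourhood $\mathcal O_k$ of $(g_k,\omega_k)$.

Let $(g,\omega)\in\mathcal O_k$. Since $\mu(\lambda)\to0$ as $\lambda\to0$, inequality (4.3) shows that $|\mu|$ attains a positive maximum on $(0,\lambda_0]$ at an interior point. At this point, Proposition 3.5 gives a smooth irreducible Yang–Mills connection $B$ for $\Phi_\xi^*g$, with energy $8\pi^2+2\mu^2$ and $\mu\neq0$.

Pushing $B$ forward by $\Phi_\xi$ gives a Yang–Mills connection $A_k$ for $g$, on a bundle isomorphic to $P$. Recall that $|\mu|\le C\lambda^2$, that $\|a\|_A\le\lambda$, and that the ansatz is flat outside $U_k$. If $\bar\lambda$ was chosen small enough, we therefore have
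$$0<E_g(A_k)-8\pi^2<\frac1k,\qquad\int_{X\setminus U_k}|F_{A_k}|^2dv_g<\frac1k.\tag{4.9}$$

At each step, we take the perturbation small enough that the sequence $(g_k,\omega_k)$ converges in $C^\infty$ to a harmonic pair $(g,\omega)$ which belongs to every $\mathcal O_k$, and which lies in a prescribed neighbourhood of $(g_0,\omega_0)$. Then $g=g_0$ outside $O$, and for this single metric there are Yang–Mills connections $A_k$ satisfying (4.9) for all $k$. Since the balls $U_k$ shrink to $x_0$, (1.3) follows. ∎
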